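# Bistable and combustion fronts are classified by measures on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, in every dimension, the entire solutions of bounded width of the unbalanced bistable or combustion equation $u_t=\Delta u+f(u)$. They correspond bijectively to the nonzero finite positive measures on $\mathbb S^{n-1}$. This yields all travelling waves of bounded width and all transition fronts, and proves the bistable and combustion analogue of the Hamel–Nadirashvili conjecture proposed by K. Wang. For the Cauchy problem with an arbitrary thick initial support, we locate the front up to a bounded error for all time. As a consequence we prove, for these nonlinearities, the asymptotic one-dimensional symmetry conjectured by Hamel and Rossi.

## 1. Introduction

Consider
$$u_t=\Delta u+f(u),\qquad x\in\mathbb R^n,\quad n\ge1. \tag{1.1}$$
We assume the following throughout.

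**(F)** The function $f$ is Lipschitz on $[0,1]$ and $f(0)=f(1)=0$. For some $b\in(0,\frac14)$ and $\gamma>0$, it is nonincreasing on $[0,b]$ and $f'\le-\gamma$ a.e. on $[1-b,1]$. There is a planar front with speed $c>0$:
$$g''-cg'+f(g)=0,\qquad g'>0,\qquad g(-\infty)=0,\quad g(0)=\tfrac12,\quad g(+\infty)=1 .$$

This includes the bistable and combustion nonlinearities satisfying (F1)–(F4) of Wang [W].

An *entire solution* is a solution on $\mathbb R^n\times\mathbb R$ with $0<u<1$. It has *bounded width* (the term is from [Z]) if:

**(BW)** For every $\varepsilon>0$ there is $L$ such that, whenever $u(x,t)\ge\varepsilon$, some $y$ with $|y-x|\le L$ has $u(y,t)\ge1-\varepsilon$.

This condition prescribes no shape, speed or monotonicity. It excludes solutions such as ground states and periodic patterns, which are not fronts between $0$ and $1$. It holds for all transition fronts and under Wang's hypotheses (H1)–(H2); see Section 8.

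### Results

Put $a=c/2$, and let $G$ be the decaying fundamental solution of $a^2-\Delta$. Let $\mathcal M$ be the set of nonzero finite positive Borel measures on $\mathbb S^{n-1}$. For $\mu\in\mathcal M$ define
$$w_\mu(x)=\int e^{a x\cdot e}\,d\mu(e),\qquad \varphi_\mu=\tfrac1a\log w_\mu,\qquad \Phi_\mu=ct+\varphi_\mu(x),\qquad V_\mu=1-|\nabla\varphi_\mu|^2 .$$
The function $V_\mu\ge0$ is small exactly where $\varphi_\mu$ is locally close to an affine function. Given a function $\Phi(x,t)$, we call a solution a *$\Phi$-front* if $u\to0$ uniformly as $\Phi\to-\infty$ and $u\to1$ uniformly as $\Phi\to+\infty$.

**Theorem 1.**

(a) For each $\mu\in\mathcal M$ there is exactly one entire solution $u_\mu$ that is a $\Phi_\mu$-front and satisfies
$$\sup_t\big|u_\mu(x,t)-g(\Phi_\mu(x,t))\big|\to0\quad\text{uniformly as }V_\mu(x)\to0. \tag{1.2}$$

(b) The map $\mu\mapsto u_\mu$ is a bijection from $\mathcal M$ onto the set of all entire solutions of bounded width. It is a homeomorphism for weak and locally uniform convergence. Moreover, $\mu\le\nu$ if and only if $u_\mu\le u_\nu$.

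(c) The measure is recovered from the solution by
$$w_\mu(x)=\lim_{t\to-\infty}\frac{c^2}{2}\,e^{-c^2t/2}\int_{\{u_\mu(\cdot,t)>1/2\}}G(x-y)\,dy .$$

A Dirac mass gives a planar front. Finitely supported measures are dense, so every entire solution of bounded width is a limit of finite mixtures of planar fronts.

**Corollary 2.**

(a) The travelling waves $v(x+\kappa t\mathbf e_n)$ of bounded width are exactly the $u_\mu$ with $\operatorname{supp}\mu\subset\{e:\kappa\, e\cdot\mathbf e_n=c\}$. For $n\ge2$ and each $\kappa>c$, they are therefore in bijection with the nonzero finite positive measures on $\mathbb S^{n-2}$.

(b) The transition fronts connecting $0$ and $1$, in the sense of [BH2, H], are exactly the $u_\mu$ with $\operatorname{supp}\mu$ contained in an open hemisphere.

(c) Every $u_\mu$ satisfies $c|\nabla u_\mu|\le\partial_tu_\mu$. Each level set is a $(1/c)$-Lipschitz graph $t=-\varphi_\mu(x)/c+O(1)$. Its blow-down is unique and equals $t=-\frac1c\max_{e\in\operatorname{supp}\mu}x\cdot e$.

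Call a nonempty measurable set $U$ *thick* if there is $r>0$ such that:

- the solution with datum $\mathbf 1_{B_r}$ tends to $1$ locally uniformly (this holds for all large $r$);
- every point of $U$ is within a fixed distance of a ball of radius $r$ contained in $U$.

**Theorem 3.** Let $U$ be thick, and let $u$ solve (1.1) with $u(\cdot,0)=\mathbf 1_U$.

(a) On $\{t\ge0\}$, the solution $u$ is a $\Phi$-front for
$$\Phi(x,t)=ct+\frac2c\log\int_U\frac{e^{-c|x-y|/2}}{(1+|x-y|)^{(n-1)/2}}\,dy .$$

(b) If $t_j\to\infty$ and $u(x_j+\cdot,t_j+\cdot)$ converges locally uniformly, the limit is $0$, $1$, or some $u_\mu$. In the last case, every point of $\operatorname{supp}\mu$ is a limit point of a sequence $\frac{y_j-x_j}{|y_j-x_j|}$ with $y_j\in U$ and $|y_j-x_j|/\operatorname{dist}(x_j,U)\to1$.

(c) Suppose $U$ is convex or, more generally,
$$\limsup_{\operatorname{dist}(x,U)\to\infty}\ \sup_{\xi,y}\ \frac{x-\xi}{|x-\xi|}\cdot\frac{y-\xi}{|y-\xi|}\le0, \tag{1.3}$$
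where $\xi$ ranges over the points of $\overline U$ nearest to $x$, and $y\in U\setminus\{\xi\}$. Then every limit in (b) is $0$, $1$, or a planar front.

### Previous results

Conical, V-shaped and pyramidal fronts, and fronts attached to convex bodies, were constructed in [HMR1, NT, T1, T2]. Classification was known under assumptions on the shape or dimension: for almost planar fronts [BH1, H], and for two-dimensional or axisymmetric waves with Lipschitz level sets [HMR2]. Guo and Wang [GW] classified bistable transition fronts with finitely many facets, which correspond to finitely supported $\mu$, and left the general case open.

Without assumptions on the shape, Wang [W] proved that level sets are Lipschitz graphs whose subsequential blow-downs solve the eikonal equation. His Problem 3 asks for the classification by measures, and suggests passing through forced mean curvature flow. We prove the classification directly and do not classify solutions of that flow. Corollary 2(c) answers his Problem 4, since every nonempty closed subset of the sphere is the support of a measure.

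The original conjecture of Hamel and Nadirashvili [HN] concerns concave KPP nonlinearities. It was recently proved by Guo, Wang and Zhou [GWZ], who also use the phase $\Phi_\mu$. Their proof relies on concavity of $f$ and linearization at the unstable state $0$, neither of which is available here.

For the Cauchy problem, the position up to $O(1)$ was known for special geometries, such as compact supports [U] and perturbations of planar or conical fronts [MN, RR]. For general thick $U$ it was known up to $o(t)$; see [HR2]. Hamel and Rossi proved asymptotic one-dimensional symmetry under (1.3) for KPP equations and conjectured it for other reactions [HR1, Conjecture 8.2]. Theorem 3(c) proves this under (F).

### Method

The phase $\varphi_\mu$ solves $P[\varphi]=0$, where
$$P[\psi]=a(1-|\nabla\psi|^2)-\Delta\psi .$$
The use of the Hopf–Cole transform and of measures on the sphere to model fronts comes from [RR, MRR]. The difficulty is that the errors of this model accumulate over infinite time. Moreover, fronts can keep edges forever, and there the model is not accurate.

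We convolve $\varphi$ with a kernel decaying like $|x|^{-n-2}$. The result $\varphi+\eta$ has a nonnegative defect $M=P[\varphi+\eta]$, which is a variance of $\nabla\varphi$. Because of the heavy tail, $M$ dominates all the errors (Lemma 3.1). This gives a supersolution of (1.1) for all time. The reflected phase $\varphi-\eta$ gives a subsolution away from the edges, and a spreading argument handles the edges. The normalization and additive corrections in these barriers follow [FM, NT, T1].

## 2. Preliminaries

Constants $C$ depend only on $n$ and $f$ unless stated otherwise. Extend $f$ by $0$ on $(-\infty,0)$ and by $-\gamma(u-1)$ on $(1,\infty)$. Write $\mathcal Nv=v_t-\Delta v-f(v)$, and let $S_t$ be the solution semigroup. By parabolic estimates, entire solutions have uniformly bounded derivatives $u_t,\nabla u,D^2u$, and sequences of translates have convergent subsequences.

The ratio $h=g''/g'$ satisfies $h'=-h^2+ch+O(1)$ on all of $\mathbb R$, so it is bounded. Near $-\infty$ we have $g''\ge cg'$, and near $+\infty$ we have $f(g)\ge\gamma(1-g)$. Hence
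$$|g''|\le Cg',\qquad g+g'\le Ce^{cz}\ \ (z\le0),\qquad g'\le Ce^{-z/C}\ \ (z\ge0). \tag{2.1}$$

### The linear equation

Let $K$ be the convolution of $G$ with a nonnegative radial function in $C_c^\infty(B_1)$. By the mean value property, we can normalize it so that $K=2a^2G$ outside $B_1$. Then $K$ is smooth, $0<K\le CG$, and $(a^2-\Delta)K\ge0$. The standard Bessel asymptotics give $\nabla\log K(x)=-ax/|x|+o(1)$ at infinity, and
$$K(x)\asymp(1+|x|)^{-\frac{n-1}2}e^{-a|x|},\qquad |D^j\log K|\le C_j(1+|x|)^{1-j}\quad(j\ge1). \tag{2.2}$$
The one-dimensional fundamental solution is $e^{-a|z|}/(2a)$, so
$$\int_{\{y\cdot e>h\}}K=e^{-ah}\qquad(|e|=1,\ h\ge1). \tag{2.3}$$

Let $C_0\ge1$ be a Lipschitz constant of $\frac1a\log K$, and put $\lambda=c/(16C_0)$. Fix a smooth nondecreasing function $k$ with $k(z)=e^{\lambda z}$ for $z\le-1$ and $k(z)=1$ for $z\ge0$.

We use the classical representation theorem [CL]: *every positive solution of $\Delta w=a^2w$ on $\mathbb R^n$ equals $w_\mu$ for a unique $\mu\in\mathcal M$.* In particular, $w_\mu\le w_\nu$ if and only if $\mu\le\nu$. It follows that
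$$\text{if an entire solution is both a $\Phi_\mu$-front and a $\Phi_\nu$-front, then }\mu\asymp\nu. \tag{2.4}$$
Indeed, evaluating at a time when $u(x,t)=\frac12$ shows that $\varphi_\mu-\varphi_\nu$ is bounded.

Let $\mu_x=e^{ax\cdot e}\mu/w_\mu(x)$. Then $\nabla\varphi_\mu(x)$ is the mean of this probability measure and $D^2\varphi_\mu(x)/a$ is its covariance. So $\varphi_\mu$ is convex and $1$-Lipschitz, and
$$V_\mu=\tfrac1a\Delta\varphi_\mu=\tfrac12\iint|e-e'|^2d\mu_x\,d\mu_x,\qquad |\nabla V_\mu|\le cV_\mu. \tag{2.5}$$
Averaging over large balls gives $\inf V_\mu=0$. If $V_{\mu_j}(x_j)\to0$, then along a subsequence $\varphi_{\mu_j}(x_j+y)-\varphi_{\mu_j}(x_j)\to e\cdot y$ locally uniformly, with $|e|=1$.

Bochner's formula gives $(a^2-\Delta)(w_\mu V_\mu)=2w_\mu|D^2\varphi_\mu|^2\ge\frac{2a^2}{n}w_\mu V_\mu^2$. A nonnegative supersolution dominates its Green potential, so
$$G*(w_\mu V_\mu^2)\le Cw_\mu V_\mu<\infty. \tag{2.6}$$

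Let $I(r)$ be the average of $e^{ar\,e\cdot\mathbf e_1}$ over $e\in\mathbb S^{n-1}$. Then $I(r)\asymp(1+r)^{-(n-1)/2}e^{ar}$. For $p>0$,
$$P[\psi]\le a(1-p^2)\text{ in }B_r(x)\quad\Longrightarrow\quad\max_{\partial B_r(x)}\psi\ge\psi(x)+\tfrac1a\log I(pr). \tag{2.7}$$
This follows from $\Delta e^{a\psi}\ge a^2p^2e^{a\psi}$ by comparison with $I(p|\cdot-x|)$. Taking $\psi=\varphi_\mu$ and $p=1$ shows that **every entire $\Phi_\mu$-front has bounded width**.

### Spreading and sliding

The first lemma is essentially in [AW]. We include a proof under (F).

**Lemma 2.1.** There is $r_0\ge1$ such that $v(\cdot,t)=S_t[(1-b)\mathbf 1_{B_{r_0}}]$ satisfies $\min_{|x|\le c't}v(x,t)\to1$ as $t\to\infty$, for every $c'\in(0,c)$.

*Proof.* Let $c'\in[a,c)$, $\langle x\rangle=\sqrt{1+|x|^2}$, $Z=A+c't-\langle x\rangle$, and $\underline v=g(Z)-qk(Z)$ with a small constant $q>0$. Then
$$\mathcal N\underline v\le\big(c'-c+C/\langle x\rangle\big)g'(Z)+E,\qquad E=f(g)-f(g-qk)-q(\partial_t-\Delta)k(Z).$$
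For a fixed large $L$ we have $E\le0$ if $Z\le-L$, $E\le-\gamma q$ if $Z\ge L$, and $E\le Cq$ otherwise. Taking $q$ small and then $A$ large gives $\mathcal N\underline v\le0$ for $t\ge0$.

The function $\underline v(\cdot,0)$ is negative outside a compact set and has supremum less than $1$. The ODE solution starting at $1-b$ tends to $1$. Hence $S_T[(1-b)\mathbf 1_{B_r}]\ge\underline v(\cdot,0)$ for suitable $T$ and $r$.

Let $r_0$ be such a radius for $c'=a$ and some $q<b$. The resulting solution eventually exceeds $1-b$ on every fixed ball. Apply the construction again with arbitrary $c'$ and arbitrarily small $q$. ∎

**Lemma 2.2.** For each $r$ there is $\varepsilon>0$ such that any entire solution with $u(x,t)\ge1-\varepsilon$ satisfies $u\ge1-b$ on $B_r(x)\times[t-r,t+r]$.

*Proof.* A limit of entire solutions that takes the value $1$ is identically $1$. ∎

**Lemma 2.3.** Let $z\in C^{2,1}(\mathbb R^n\times\mathbb R)$ be bounded, with $z_t\le\Delta z$ on $\{z>0\}$. If $z_+\to0$ uniformly as $\Phi_\mu\to-\infty$, then $z\le0$.

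*Proof.* We have $z_+(\cdot,t)\le e^{\theta\Delta}z_+(\cdot,t-\theta)$. Also $\Phi_\mu(y,t-\theta)\le\Phi_\mu(x,t)-a\theta$ when $|y-x|\le a\theta$. Let $\theta\to\infty$. ∎

**Lemma 2.4.** Let $u,\tilde u$ be entire $\Phi_\mu$-fronts, and suppose $u\ge\tilde u$ fails somewhere. Then there are $\tau>0$ and points $(x_j,t_j)$, with $\Phi_\mu(x_j,t_j)$ bounded, along which the translates of $u,\tilde u$ converge to limits satisfying $u_\infty(x,t+\tau)\equiv\tilde u_\infty(x,t)$.

*Proof.* Choose $L$ so that both solutions are at most $b$ on $\{\Phi_\mu\le-L\}$ and at least $1-b$ on $\{\Phi_\mu\ge L\}$. Put $\Sigma=\{|\Phi_\mu|\le L\}$ and $u^\tau=u(\cdot,\cdot+\tau)$. If $\tau\ge0$ and $u^\tau\ge\tilde u$ on $\Sigma$, then $u^\tau\ge\tilde u$ everywhere, by (F) and Lemma 2.3.

By Lemma 2.2, $\sup_\Sigma\tilde u<1$. So $u^\tau\ge\tilde u$ for large $\tau$. Let $\tau$ be the least nonnegative value with this property. It is positive by assumption. Since $u_t$ is bounded, minimality forces $\inf_\Sigma(u^\tau-\tilde u)=0$. Translate along a minimizing sequence, and use the strong maximum principle and forward uniqueness. ∎

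**Lemma 2.5** (cf. [BH1]). If $|e|=1$, an entire $(x\cdot e+ct)$-front equals $g(x\cdot e+ct+h)$ for some $h$.

*Proof.* Apply Lemma 2.4 with $\tilde u=u(x+y,t-y\cdot e/c)$. A limiting front cannot be invariant under a translation that changes $x\cdot e+ct$. Hence $u\ge\tilde u$ for every $y$, and so $u=\tilde g(x\cdot e+ct)$.

Normalize $\tilde g(0)=\frac12$ and apply Lemma 2.4 with $\tilde u=g(x\cdot e+ct)$. Either $\tilde g$ is a translate of $g$, or $\tilde g\ge g$ with equality at $0$. In the latter case $\tilde g=g$. ∎

## 3. Smoothing the phase

Let $R$ be large. A *phase* is a function $\varphi=\frac1a\log w$ of one of two types.

- **Type I:** $w=w_\mu$. Put $d\equiv\infty$ and $\Omega=\mathbb R^n$.
- **Type II:** $w=K*m$, where $m\ge0$ is bounded and measurable, vanishes outside a nonempty set $U$, and $\inf_Uw>0$. Put
$$d=\operatorname{dist}(\cdot,U),\qquad d_0=1+\sup\varphi-\inf_U\varphi,\qquad\Omega=\{d>d_0+R\}.$$

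In both cases, differentiation under the integral and (2.2) give
$$|\nabla\varphi|\le C_0,\qquad |D^j\varphi|\le C_j\ \ (j\ge 2),\qquad D^2\varphi\ge-C/d .$$
For the last inequality, $D^2\varphi$ is an average of Hessians of $\frac1a\log K$ plus a nonnegative covariance term. The function $\sigma=P[\varphi]=(a^2w-\Delta w)/(aw)$ satisfies $0\le\sigma\le C$ and vanishes on $\{d>1\}$.

Let $\rho(y)=c_nR^2(R^2+|y|^2)^{-(n+2)/2}$, normalized to have integral $1$. Define
$$\eta=\varphi*\rho-\varphi,\qquad\psi^\pm=\varphi\pm\eta,\qquad M=P[\psi^+],$$
and
$$E[\psi]=|D^2\psi|^2+|\Delta^2\psi|+|\nabla P[\psi]|+|\Delta P[\psi]| .$$

**Lemma 3.1.** There are $C,R_0,\varepsilon_1>0$, independent of the phase, such that the following hold for all $R\ge R_0$.

(a) $|\eta|\le CR$, $0\le M\le C$, and $|\nabla M|+|D^2M|\le CM/R$. In Type II,
$$M\ge\frac{R^2}{C(R+d_0+d)^2}.$$

(b) $E[\psi^+]\le CM/R$ in $\Omega$.

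(c) $P[\psi^-]\le-M$ on $\{d>1\}$. In $\Omega\cap\{M\le\varepsilon_1\}$,
$$|P[\psi^-]|\le CM,\qquad E[\psi^-]\le CM\big(\sqrt M+1/R\big).$$

*Proof.* **Step 1: the variance identity.** Fix $x$ and put $p=\nabla\psi^+(x)$. Convolving $P[\varphi]=\sigma$ with $\rho$ gives
$$M(x)=a\int|\nabla\varphi(y)-p|^2\rho(x-y)\,dy+\sigma*\rho(x). \tag{3.1}$$
The first term equals $\frac a2\iint|\nabla\varphi(y)-\nabla\varphi(y')|^2\rho(x-y)\rho(x-y')\,dy\,dy'$. We have $\int|y|\rho\le CR$ and $|D^j\rho|\le C_j(R+|y|)^{-j}\rho$. These facts give the first three assertions of (a).

Writing $D^j\psi^+=(\nabla\varphi-p)*D^{j-1}\rho$ and using Cauchy–Schwarz,
$$|D^j\psi^+|\le CR^{1-j}\sqrt M\qquad(j=2,3,4). \tag{3.2}$$
The lower bound for $\rho$ on $B_r$ gives
$$\frac1{|B_r|}\int_{B_r(x)}\big(|\nabla\varphi-p|^2+\sigma\big)\le C\frac{r^2}{R^2}M(x)\qquad(r\ge R). \tag{3.3}$$

In Type II take $r=R+4(d_0+C_0d(x))$. Suppose the left side of (3.3) is below a sufficiently small constant. Averaging $1=|\nabla\varphi|^2+(\sigma+\Delta\varphi)/a$ over $B_r(x)$ gives $|p|\ge\frac12$. The function
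$$y\mapsto r^{-1}\big(\varphi(x+ry)-\varphi(x)\big)-p\cdot y$$
is uniformly Lipschitz, vanishes at $0$, and has small gradient in $L^2(B_1)$. By Arzelà–Ascoli its absolute value is at most $\frac14$ on $B_1$. Therefore $\sup\varphi-\varphi(x)\ge r/4>d_0+C_0d(x)$, contradicting the definition of $d_0$. So the left side of (3.3) is bounded below, and (a) follows.

If $M$ vanishes somewhere, then $\varphi$ is affine and the remaining assertions are trivial. Assume $M>0$.

**Step 2: small $M$ forces smoothness.** Let $x\in\Omega$ with $M=M(x)\le\varepsilon_1$. By (a), $d(x)\ge R/(C\sqrt M)$. Set
$$\ell=\min\{M^{-1/2},(R^2/M)^{1/4}\},\qquad r=\max\{R,\ell\}.$$
For small $\varepsilon_1$ and large $R_0$,
$$\ell\ge1,\qquad r\sqrt M/R=1/\ell,\qquad\ell^2\le Cd(x),\qquad8r\le d(x).$$
We claim that
$$|\nabla\eta(x)|\le C\sqrt M,\qquad|D^j\varphi|\le C\ell^{-j}\ \text{ on }B_\ell(x)\quad(j=2,3,4). \tag{3.4}$$

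The function $\varphi(y)-p\cdot y+C\sqrt M|y-x|^2/R$ is convex on $B_{4r}(x)$. The gradient of a convex function is bounded on a ball by a constant times its root mean square on the doubled ball. So (3.3) gives
$$|\nabla\varphi-p|\le Cr\sqrt M/R=C/\ell\quad\text{on }B_{2r}(x).$$
The same argument with $R$ in place of $r$ proves the first part of (3.4).

For $x'\in B_\ell(x)$ and $|y|\le1$ we now have
$$h(y):=e^{-a\ell p\cdot y}\,\frac{w(x'+\ell y)}{w(x')}\le C .$$
The integral defining $w$ writes $h=\int e^{F_\omega}d\pi(\omega)$, where $\pi$ is a probability measure and $F_\omega(0)=0$. In Type I each $F_\omega$ is linear. In Type II,
$$F_\omega(y)=\log K(x'+\ell y-\omega)-\log K(x'-\omega)-a\ell p\cdot y,\qquad\omega\in U,$$
so $|D^jF_\omega|\le C\ell^jd(x)^{1-j}\le C$ for $j=2,3,4$.

Evaluating $h$ at $\pm\mathbf e_i$ gives $\int e^{|\partial_iF_\omega(0)|}d\pi\le C$. Hence the derivatives of $h$ at $0$ of order at most four are bounded. Since $h(0)=1$, so are those of $\log h$. As $D^j\log h(0)=a\ell^jD^j\varphi(x')$ for $j\ge2$, this proves (3.4).

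**Step 3: fourth derivatives.** We show that
$$|D^4\psi^+|\le CM/R^2\quad\text{in }\Omega. \tag{3.5}$$
If $M\ge R^{-2}$, this follows from (3.2). Otherwise Step 2 applies, with $\ell\ge R$ and $\ell^{-4}=M/R^2$.

Let $\chi$ be a standard cutoff supported in $B_\ell$ and equal to $1$ on $B_{\ell/2}$. By (3.4), $|D^4\varphi*(\chi\rho)(x)|\le C\ell^{-4}$. Three integrations by parts bound the remaining part by
$$C\ell^{-3}\int_{|y|\ge\ell/2}|\nabla\varphi(x-y)-p|\,\rho(y)\,dy\le C\ell^{-3}\sqrt M\,\frac R\ell\le C\ell^{-4}.$$
This proves (3.5). Together with (a) and (3.2), it gives (b).

**Step 4: the reflected phase.** Since $P$ is quadratic,
$$P[\psi^-]=2\sigma-M-2a|\nabla\eta|^2 .$$
This gives the first assertion of (c). At the points of Step 2, $\sigma$ vanishes in a neighbourhood, and (3.2), (3.4), (3.5) give
$$|\nabla\eta|\le C\sqrt M,\qquad|D^2\psi^-|+|D^2\eta|+|D^3\eta|\le C\ell^{-2},\qquad|D^4\psi^-|\le C\ell^{-4}.$$
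Since $\ell^{-2}=\sqrt M\max\{\sqrt M,1/R\}$, the rest of (c) follows. ∎

## 4. Barriers

Choose $\xi_0\in(0,\frac12)$ with $a\xi_0^{-1/2}\ge c+\sup|g''/g'|$. Fix a smooth nonincreasing $J:[0,\infty)\to[\frac12,\infty)$ with $J(\xi)=\xi^{-1/2}$ on $[\xi_0,2]$ and $J(\xi)\le\xi^{-1/2}$ on $(0,\xi_0]$.

For a phase $\varphi$ and $q_0\in[0,c/4]$, set
$$q(t)=q_0e^{-\delta_0t},\qquad s^\pm=J(|\nabla\psi^\pm|^2),\qquad\Theta^\pm=ct+\psi^\pm(x)\pm\int_0^tq,$$
and define
$$v^\pm=g(s^\pm\Theta^\pm)\pm\alpha\,(M+q)\,k(\Theta^\pm). \tag{4.1}$$
Adding a constant to $\varphi$ adds it to $\Theta^\pm$ and leaves $M,\eta,s^\pm,\Omega$ unchanged.

**Lemma 4.1.** There are $\alpha,\delta_0,\varepsilon_0>0$ such that, for all large $R$ and every phase,
$$\mathcal Nv^+\ge0\ \text{ in }\Omega,\qquad\mathcal Nv^-\le0\ \text{ in }\Omega\cap\{M<\varepsilon_0\}.$$
This holds for $t\ge0$, and for all $t$ if $q_0=0$.

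*Proof.* Drop the superscripts, and put $Y=1-|\nabla\psi|^2$, $P=P[\psi]$ and $\widehat M=M+q$. Given $\delta_0$, Lemma 3.1 lets us take $\varepsilon_0$ small and $R$ large so that, at the points considered,
$$\pm P\ge M,\qquad E[\psi]+|\nabla M|+|\Delta M|\le\delta_0M .$$
Since $aY=P+\Delta\psi$, for the minus sign we may also require $Y^2\le\delta_0M$. For small $\delta_0$ we then have $|\Delta\psi|\le c/4$ and $|\nabla\psi|^2\le\frac32$. For the minus sign we also have $|\nabla\psi|^2\ge\frac12$.

We use the two identities
$$a\Delta Y=\Delta^2\psi+\Delta P,\qquad\Delta Y+2a\nabla\psi\cdot\nabla Y=-2|D^2\psi|^2+2\nabla\psi\cdot\nabla P .$$
They give $|\Delta Y|+|\nabla\psi\cdot\nabla Y|\le CE[\psi]$. Also $|\nabla Y|^2\le C|D^2\psi|^2$. Thus
$$|\Delta s|+|\nabla s\cdot\nabla\psi|+|\nabla s|^2\le C\delta_0M .$$
A direct calculation, using $|g''|\le Cg'$, now yields
$$\mathcal N[g(s\Theta)]=g'(s\Theta)\Big[s(P\pm q)+B+O\big(\delta_0M(1+\Theta^2)\big)\Big],$$
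where
$$B=as(1+|\nabla\psi|^2)-c+\frac{g''}{g'}(s\Theta)\,(1-s^2|\nabla\psi|^2).$$
If $|\nabla\psi|^2\ge\xi_0$, then $B=as(1-|\nabla\psi|)^2$, so $0\le B\le CY^2$. The case $|\nabla\psi|^2<\xi_0$ occurs only for the plus sign, and then $B\ge0$ by the choice of $\xi_0$. By (2.1), $g'(s\Theta)(1+\Theta^2)\le Ck(\Theta)$. Therefore
$$\pm\mathcal N[g(s\Theta)]\ge\tfrac12\widehat Mg'(s\Theta)-C\delta_0\widehat Mk(\Theta). \tag{4.2}$$

Let $h=\alpha\widehat Mk(\Theta)$, with $\alpha\le1$ so small that $h\le b/2$. Fix $L_b\ge1$ with $g(-L_b/2)\le b/2$ and $g(L_b/2)\ge1-b/2$. The quantity $\pm\mathcal Nv^\pm$ is the left side of (4.2) plus
$$(\partial_t-\Delta)h\pm\big(f(g)-f(g\pm h)\big).$$
The terms containing derivatives of $\widehat M$ are $O(\delta_0\widehat Mk)$. The rest is bounded below by:

- $\lambda h\,(c\pm q-\Delta\psi-\lambda|\nabla\psi|^2)\ge\lambda ch/4$, if $\Theta\le-L_b$;
- $\gamma h$, if $\Theta\ge L_b$;
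- $-C\alpha\widehat M$, if $|\Theta|\le L_b$.

Choose $\alpha$ so that in the last case $C\alpha\le\frac14g'(s\Theta)$. In all cases we obtain $\pm\mathcal Nv^\pm\ge(\gamma_1-C\delta_0)\widehat Mk(\Theta)$, with $\gamma_1>0$ independent of $\delta_0$. Finally take $\delta_0$ small. ∎

Since $g(z/2)=o(k(z))$ as $z\to-\infty$, formula (4.1) has the following elementary consequence. For every $\varepsilon>0$ there is $\varepsilon'>0$, independent of $R$ and of the phase, such that wherever $M+q\ge\varepsilon$,
$$v^+\ge\min\{1,\varepsilon'e^{\lambda\Theta^+}\},\qquad v^-\le1-\varepsilon',\qquad v^-\le0\ \text{ if }\Theta^-\le-1/\varepsilon'. \tag{4.3}$$
At all points,
$$v^+\le Ce^{\lambda\Theta^+},\qquad v^-\ge1-b\ \text{ if }\Theta^-\ge L_b. \tag{4.4}$$

The next lemma shows that $v^-$ is a lower barrier even at edges, where it need not be a subsolution.

**Lemma 4.2.** For all large $R$ there is $T_0\ge1$, independent of the phase, with the following property. Let $u:\mathbb R^n\times[0,\infty)\to[0,1]$ be continuous, solve (1.1) for $t>T_0$, and satisfy $u(\cdot,t)\ge S_{t-t'}u(\cdot,t')$ for $0\le t'\le t$. If $u\ge v^-$ on $\mathbb R^n\times[0,T_0]$ and on $\Omega^c\times[0,\infty)$, then $u\ge v^-$ everywhere.

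*Proof.* Let $x\in\Omega$ with $M(x)\ge\varepsilon_0$. By Lemma 3.1(a) and (c), on $B_R(x)$ we have
$$P[\psi^-]\le-M\le-\varepsilon_0/C=:a\big(1-(1+3\beta)^2\big),$$
where $\beta>0$ does not depend on $R$. For large $R$, (2.7) gives a point $y$ with
$$|y-x|=R,\qquad\psi^-(y)\ge\psi^-(x)+(1+2\beta)R .$$
Put $T_0=(1+\beta)R/c$, and let $\varepsilon'$ correspond to $\varepsilon_0$ in (4.3).

Suppose $u\ge v^-$ up to a time $t_1\ge T_0$, and let $t\in[t_1,t_1+1]$. If $\Theta^-(x,t)\le-1/\varepsilon'$, then $v^-(x,t)\le0\le u(x,t)$. Otherwise, on $B_{r_0}(y)$,
$$\Theta^-(\cdot,t-T_0)\ge\beta R-1/\varepsilon'-3C_0r_0\ge L_b .$$
Hence $u(\cdot,t-T_0)\ge1-b$ on that ball. For large $R$, Lemma 2.1 with $c'=c/(1+\beta)$ gives $u(x,t)\ge1-\varepsilon'\ge v^-(x,t)$.

Thus $u\ge v^-$ outside $\Omega\cap\{M<\varepsilon_0\}$ up to time $t_1+1$. Lemma 4.1 and the comparison principle give the inequality inside this set. Iterate. ∎

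Write $v_\mu^\pm$ for the barriers of $\varphi_\mu$ with $q_0=0$.

**Lemma 4.3.** For all large $R$ and every $\mu$, we have $v_\mu^-\le v_\mu^+$.

*Proof.* Let $D(y)=\varphi_\mu(x+y)-\varphi_\mu(x)-y\cdot\nabla\varphi_\mu(x)\ge0$. Then $\eta(x)=\int D\rho$ and $\nabla\eta(x)=-\int D\nabla\rho$. So $\eta\ge0$ and $|s^+-s^-|\le C|\nabla\eta|\le C\eta/R$. It follows that
$$s^+\Theta^+-s^-\Theta^-=(s^+-s^-)\Phi_\mu+(s^++s^-)\eta\ge0\qquad\text{if }|\Phi_\mu|\le R/C .$$
Let $R$ be large. If $\Phi_\mu\ge R/C$, then $v^+_\mu\ge1-b$, and $v^+_\mu\ge1$ where $M\ge\varepsilon_0$. If $\Phi_\mu\le-R/C$, then $v^-_\mu\le b$, and $v^-_\mu\le0$ where $M\ge\varepsilon_0$.

So on $\{v_\mu^->v_\mu^+\}$ we have $M<\varepsilon_0$, and both values lie in an interval on which $f$ is nonincreasing. Apply Lemmas 4.1 and 2.3 to $v_\mu^--v_\mu^+$. ∎

**From now on $R$ and $T_0$ are fixed.** They depend only on $n$ and $f$.

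Dominated convergence and the uniform $C^2$ bounds give one more fact. If phases $\varphi_j$ satisfy $\varphi_j(x_j+y)-\varphi_j(x_j)\to e\cdot y$ locally uniformly, with $|e|=1$, then
$$\eta_j(x_j)\to0,\qquad M_j(x_j)\to0,\qquad s_j^\pm(x_j)\to1. \tag{4.5}$$

## 5. The position of the front

For a set $U$, put $\varphi_U=\frac1a\log(K*\mathbf 1_U)$ and $\Phi_U=ct+\varphi_U$.

**Proposition 5.1.** Let $U$ be nonempty and measurable, let $d=\operatorname{dist}(\cdot,U)$, and let $0\le u\le1$ solve (1.1) for $t>0$. Suppose that, for some $A\ge1$,
$$K*\mathbf 1_U\ge1/A\ \text{ on }U,\qquad u(\cdot,0)\le Ae^{-cd/8},\qquad u(\cdot,A)\ge1-b\ \text{ on }U+B_{r_0}.$$
Then $u$ is a $\Phi_U$-front on $\{t\ge0\}$, with moduli of convergence depending only on $A,n,f$.

*Proof.* Constants in this proof may depend on $A$. We have $d_0\le C$ and $-C-C_0d\le\varphi_U\le C$. On $\Omega^c$, $d\le C$ and $M\ge1/C$. Take $q_0=c/4$.

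Use the phase $\varphi_U+C_1$. For large $C_1$, (4.3) gives $v^+\ge1$ on $\Omega^c\times[0,\infty)$ and $v^+(\cdot,0)\ge u(\cdot,0)$. By Lemma 4.1 and (4.4),
$$u\le v^+\le Ce^{\lambda\Phi_U}.$$

Next use the phase $\varphi_U-C_2$. For large $C_2$, (4.3) gives $v^-\le0$ for $0\le t\le T_0$, and $v^-\le1-\varepsilon'$ on $\Omega^c\times[0,\infty)$. By Lemma 2.1 there is $t_0$, depending only on $A,n,f$, with $u\ge1-\varepsilon'$ on $\Omega^c\times[t_0,\infty)$. Lemma 4.2 gives $u(\cdot,t_0+\cdot)\ge v^-$.

Since $\varphi_U$ is bounded above, large values of $\Phi_U$ force $t\ge t_0$. So $u\ge1-b$ on $\{\Phi_U\ge C\}$. If $\Phi_U(x,t)$ is large, this bound holds on $B_{r_0}(x)$ at a time long before $t$. Lemma 2.1 then shows that $u(x,t)$ is close to $1$. ∎

The hypotheses hold for a thick set $U$ with datum $\mathbf 1_U$. By (2.2), **this proves Theorem 3(a).**

## 6. The solutions $u_\mu$

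**Existence.** Let $u^T=\min\{v_\mu^+,1\}$ for $t\le-T$, and continue it as a solution of (1.1) for $t>-T$. By Lemma 4.1, $u^T\le v_\mu^+$ and $u^T(\cdot,t)\ge S_{t-t'}u^T(\cdot,t')$ for $t'\le t$. Lemmas 4.3 and 4.2, with the time origin at $-T-T_0$, give $u^T\ge v_\mu^-$. A limit as $T\to\infty$ is a solution on $\mathbb R^n\times\mathbb R$ with
$$v_\mu^-\le u\le v_\mu^+. \tag{6.1}$$
By (4.4) and Lemma 2.1, any $[0,1]$-valued solution satisfying (6.1) is a $\Phi_\mu$-front, and hence $0<u<1$. By (4.5) it satisfies (1.2). All moduli are independent of $\mu$.

**Uniqueness.** Let $u,\tilde u$ be entire $\Phi_\mu$-fronts satisfying (1.2). If $u\ge\tilde u$ fails, take $\tau$ and $(x_j,t_j)$ from Lemma 2.4. The measures $e^{a(x_j\cdot e+ct_j)}\mu$ have masses $e^{a\Phi_\mu(x_j,t_j)}$, so a subsequence converges to some $\nu\in\mathcal M$. Both $u_\infty$ and $\tilde u_\infty$ satisfy (1.2) for $\nu$.

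Evaluate $u_\infty(x,t+\tau)=\tilde u_\infty(x,t)$ at points with $\Phi_\nu=0$ and $V_\nu\to0$. This gives $g(c\tau)=g(0)$, a contradiction. By symmetry $u=\tilde u$. This proves Theorem 1(a).

Uniqueness and the uniform moduli show that $\mu\mapsto u_\mu$ is continuous. They also give
$$u_\mu(x+y,t+\tau)=u_{\mu'}(x,t),\qquad\mu'=e^{a(y\cdot e+c\tau)}\mu. \tag{6.2}$$

**Injectivity.** Suppose $u_\mu=u_\nu$. By (2.4), $\mu\asymp\nu$, and so $V_\mu\asymp V_\nu$ by (2.5). Thus $\varphi_\nu-\varphi_\mu$ is bounded and, by (1.2), tends to $0$ as $V_\mu\to0$. Hence for each $\varepsilon>0$ there is a constant $C'$ with
$$h:=w_\nu-(1+\varepsilon)w_\mu\le C'w_\mu V_\mu^2 .$$
The mean of $h$ over $\partial B_r(x)$ is $I(r)h(x)$. By (2.6),
$$h(x)\int_{B_r}G(y)I(|y|)\,dy$$
is therefore bounded above as $r\to\infty$. The integral diverges, because $G(y)I(|y|)\asymp|y|^{1-n}$ at infinity. So $h\le0$. Letting $\varepsilon\to0$ and exchanging $\mu$ and $\nu$ gives $\mu=\nu$.

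**Continuity of the inverse.** If $u_{\mu_j}\to u_\mu$, the uniform front property shows that $\Phi_{\mu_j}(0,0)$ is bounded. So $(\mu_j)$ is relatively compact in $\mathcal M$. By continuity and injectivity, its only limit point is $\mu$.

**Monotonicity.** First let $\mu\le\nu$ with $\mu\asymp\nu$. Both solutions are $\Phi_\mu$-fronts. If $u_\nu\ge u_\mu$ fails, then Lemma 2.4, (6.2), continuity and injectivity give measures $\mu_\infty\le\nu_\infty$ in $\mathcal M$ with $e^{ac\tau}\nu_\infty=\mu_\infty$ and $\tau>0$. This is impossible. For general $\mu\le\nu$, replace $\mu$ by $(1-\varepsilon)\mu+\varepsilon\nu$ and let $\varepsilon\to0$.

## 7. Every entire solution of bounded width is some $u_\mu$

Let $u$ satisfy (BW). In this section constants may depend on $u$.

### Step 1: exponential tails

Let $T_1$ be a time after which the solution in Lemma 2.1 exceeds $\frac12$ on $\{|x|\le at\}$. By (BW) and Lemma 2.2,
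$$u(y,t)\ge\varepsilon\ \Longrightarrow\ u\ge1-b\text{ on }B_{r_0}(y')\times[t,t+T_1]\text{ for some }y'\text{ with }|y'-y|\le C_\varepsilon. \tag{7.1}$$
Fix $(x,t)$ with $D=\operatorname{dist}(x,\{u(\cdot,t)>\frac12\})>0$. Lemma 2.1 and (7.1) have two consequences.

- If $\theta\ge0$ and $u(y,t-\theta)\ge b$, then $|x-y|\ge D+a\theta-C$.
- We have $\sup_{|y-x|\le a\theta}u(y,t-\theta)\to0$ as $\theta\to\infty$, since otherwise $u(x,t)=1$.

Use $f(u)\le C\mathbf 1_{\{u\ge b\}}$ in Duhamel's formula and send the initial time to $-\infty$. The initial term vanishes by the second consequence. For large $D$, the first consequence and the Gaussian tail bound give
$$u(x,t)\le C\int_0^\infty e^{-(D-C+a\theta)^2/(8\theta)}\,d\theta\le Ce^{-cD/8}. \tag{7.2}$$
After enlarging $C$, the final bound holds for all $D\ge0$.

### Step 2: the measure

For $\tau\in\mathbb R$ put
$$U_\tau=\{u(\cdot,-\tau/c)>\tfrac12\},\qquad w_\tau=e^{a\tau}K*\mathbf 1_{U_\tau},\qquad\varphi_\tau=\tfrac1a\log w_\tau .$$
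By (7.1), (7.2) and Lemma 2.1, Proposition 5.1 applies from the initial time $-\tau/c$, with $A$ independent of $\tau$. So $u$ is a $(ct+\varphi_\tau)$-front on $\{t\ge-\tau/c\}$, uniformly in $\tau$.

Since $0<u(0,0)<1$, the values $\varphi_\tau(0)$ are bounded for $\tau\ge0$. Since $\varphi_\tau\ge\tau-C-C_0\operatorname{dist}(\cdot,U_\tau)$, it follows that $\operatorname{dist}(0,U_\tau)\to\infty$ as $\tau\to\infty$.

Thus every sequence $\tau\to\infty$ has a subsequence along which $w_\tau$ converges locally uniformly to a positive solution of $\Delta w=a^2w$ on $\mathbb R^n$. Fix such a limit $w=w_\mu$, and omit the index $\mu$ from $\varphi,\Phi,V$. Passing to the limit shows that $u$ is a $\Phi$-front. We will prove that $u=u_\mu$.

The front property gives a constant $L_*$ such that, for all $\tau$,
$$\{\varphi\ge\tau+L_*\}\subset U_\tau\subset\{\varphi>\tau-L_*\}. \tag{7.3}$$
As $\varphi$ is $1$-Lipschitz and $2\lambda\le c/8$, (7.2) gives
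$$u\le Ce^{2\lambda\Phi}. \tag{7.4}$$
We also have
$$|\varphi_\tau-\min\{\varphi,\tau\}|\le C. \tag{7.5}$$
To see this, note that by (2.7) and (7.3) the set $\{\varphi\ge\tau-L_*-1\}$ lies within bounded distance of $U_\tau$. So $w_\tau\asymp e^{a\tau}$ there. On its complement, $w$ and $w_\tau$ are bounded solutions of $\Delta w=a^2w$ with comparable boundary values. The maximum principle gives (7.5).

### Step 3: barriers with an arbitrarily small shift

We now remove the bounded error in the position. We modify the source of $w_\tau$ where the front is not flat, and show in Step 4 that this modification disappears in the limit.

Fix $\varepsilon\in(0,c/4]$. We will choose $\Lambda\ge2$, then $L$, then $\delta>0$, all independent of $\tau$. Let $\varphi_\tau^\pm$ be the Type II phases, with $U=U_\tau$, whose sources are
$$m_\tau^\pm=e^{a\tau}\mathbf 1_{U_\tau}\big(\mathbf 1_{\{V<\delta\}}+\Lambda^{\pm1}\mathbf 1_{\{V\ge\delta\}}\big).$$
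Then $\varphi_\tau^-\le\varphi_\tau\le\varphi_\tau^+$ and $|\varphi_\tau^\pm-\varphi_\tau|\le\frac1a\log\Lambda$. Both phases have $d_0\le C_\Lambda$.

Put $t_\tau=(L-\tau)/c$. Let $v^+$ be the upper barrier of $\varphi_\tau^+$ and $v^-$ the lower barrier of $\varphi_\tau^-$, both started at time $t_\tau$ with $q_0=\varepsilon$. Thus
$$q=\varepsilon e^{-\delta_0(t-t_\tau)},\qquad\Theta^\pm=ct+\psi^\pm\pm\int_{t_\tau}^tq,\qquad|\Theta^\pm-ct-\varphi_\tau^\pm|\le C .$$

**Claim.** The parameters can be chosen so that
$$v^-\le u\le v^+\qquad\text{for }t\ge t_\tau. \tag{7.6}$$

By Lemmas 4.1 and 4.2, it suffices to check (7.6) on the two sets
$$Q=\mathbb R^n\times[t_\tau,t_\tau+T_0],\qquad Q'=\{\operatorname{dist}(\cdot,U_\tau)\le C_\Lambda+R\}\times[t_\tau,\infty).$$
On $Q$ we have $q\ge\varepsilon e^{-\delta_0T_0}$. So (4.3) holds there, with $\varepsilon'$ independent of $\Lambda,L,\delta,\tau$.

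*(i) Choice of $\Lambda$.* By (4.3), (7.4) and the front property, there is $L_1$, independent of $\Lambda,L,\delta,\tau$, such that on $Q$
$$\Theta^+\ge\Phi+L_1\Longrightarrow u\le v^+,\qquad\Theta^-\le\Phi-L_1\Longrightarrow v^-\le u .$$
Using (7.5), fix $\Lambda$ so large that (7.6) holds at every point of $Q$ where
$$\varphi(x)\le\tau\qquad\text{and}\qquad\pm\big(\varphi_\tau^\pm-\varphi_\tau\big)(x)\ge\tfrac1a\log(\Lambda/2)\ \text{ for both signs}. \tag{7.7}$$

*(ii) Points far from the front.* For $t\ge t_\tau$, (7.5) gives
$$|\Theta^\pm-\min\{\Phi,ct+\tau\}|\le C_\Lambda,\qquad ct+\tau\ge L .$$
By (4.3), (7.4) and the front property, there is therefore $L_2$, independent of $L,\delta,\tau$, such that (7.6) holds on $Q\cap\{|\Phi|\ge L_2\}$ whenever $L\ge L_2$. For the upper bound at very negative $\Phi$, we use that (7.4) has exponent $2\lambda$ while (4.3) has exponent $\lambda$.

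On $Q'$, both phases have $M\ge1/C_\Lambda$, and $\Phi\ge L-C_\Lambda$ by (7.3). So (4.3) and the front property give (7.6) on $Q'$ for large $L$.

It remains to treat $\Sigma=Q\cap\{|\Phi|\le L_2\}$. There,
$$L-L_2\le\tau-\varphi(x)\le L+L_2+cT_0. \tag{7.8}$$
Also $\alpha qk(\Theta^\pm)\ge2\zeta$ on $\Sigma$, for some $\zeta>0$ independent of $L,\delta,\tau$.

*(iii) Flat points.* We find $L$ and $\delta'>0$ such that, for all $\delta$ and $\tau$, every point of $\Sigma$ with $V(x)\le\delta'$ satisfies
$$\big|g\big(s^\pm(ct+\psi^\pm)\big)-g(ct+\varphi_\tau^\pm)\big|\le\zeta,\qquad|u-g(ct+\varphi_\tau)|\le\zeta. \tag{7.9}$$
Since $\varphi_\tau^-\le\varphi_\tau\le\varphi_\tau^+$, these inequalities imply (7.6) at such points.

For the first inequality, take any sequence of parameters and points of $\Sigma$ with $L_j\to\infty$ and $V(x_j)\to0$. Along a subsequence, $w(x_j+y)/w(x_j)\to e^{ae\cdot y}$ for some unit vector $e$. By (7.3), (7.5) and (7.8), the functions $\exp\big(a\varphi^\pm_{\tau_j}(x_j+y)\big)/w(x_j)$ converge, along a further subsequence, to solutions of $\Delta w=a^2w$ on $\mathbb R^n$ comparable to $e^{ae\cdot y}$. By the representation theorem, these are multiples of $e^{ae\cdot y}$. So (4.5) applies. Hence the first inequality holds for all large $L$ and small $\delta'$.

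Fix such an $L$, large enough for (ii) and with $L\ge L_2+L_*+1$. For the second inequality, take any $\tau_j$ and points $(x_j,t_j)$ of the corresponding sets $\Sigma$, with $V(x_j)\to0$. By Lemma 2.5, along a subsequence,
$$u(x_j+y,t_j+t)\to g(e\cdot y+ct+h),\qquad ct_j+\tau_j\to L'\ge L .$$
By (7.3), $|h|\le L_2+L_*$. The indicator functions of $U_{\tau_j}-x_j$ converge a.e. to that of $\{e\cdot y>L'-h\}$. Since $L'-h\ge1$, (2.3) gives
$$ct_j+\varphi_{\tau_j}(x_j)\to L'-(L'-h)=h .$$
Also $u(x_j,t_j)\to g(h)$. So the second inequality in (7.9) holds after decreasing $\delta'$.

*(iv) The remaining points.* By (7.5) and (7.8), $e^{-a\tau}w_\tau$ has a positive lower bound on $\Sigma$, independent of $\tau$. Choose $r$ so large that $e^{a\tau}\int_{|y|>r}K\le w_\tau/\Lambda$ on $\Sigma$, and set $\delta=\delta'e^{-cr}$.

If $(x,t)\in\Sigma$ and $V(x)>\delta'$, then $V\ge\delta$ on $B_r(x)$ by (2.5). Therefore
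$$K*m_\tau^+(x)\ge\tfrac\Lambda2w_\tau(x),\qquad K*m_\tau^-(x)\le\tfrac2\Lambda w_\tau(x).$$
Together with (7.8), this is (7.7). The claim is proved.

### Step 4: passage to the limit

For fixed $x$, (7.3) and (2.6) give
$$|K*m_\tau^\pm-w_\tau|(x)\le\frac{C\Lambda}{\delta^2}\int_{\{\varphi>\tau-L_*\}}G(x-y)\,w(y)V(y)^2\,dy\longrightarrow0\qquad(\tau\to\infty).$$
So $\varphi_\tau^\pm\to\varphi$ along the subsequence of Step 2. By the uniform derivative bounds and dominated convergence, the associated $\psi^\pm$, $s^\pm$ and $M$ converge too. At fixed $t$ we have $q\to0$ and $\int_{t_\tau}^tq\to\varepsilon/\delta_0$. Hence (7.6) yields
$$v_\mu^-\Big(x,t-\frac{\varepsilon}{c\delta_0}\Big)\le u(x,t)\le v_\mu^+\Big(x,t+\frac{\varepsilon}{c\delta_0}\Big).$$
Letting $\varepsilon\to0$ gives (6.1). By Section 6, $u=u_\mu$.

By injectivity, all subsequential limits in Step 2 coincide. Since $K=2a^2G$ outside $B_1$, this proves Theorem 1(c). That formula shows that $u_\mu\le u_\nu$ implies $w_\mu\le w_\nu$, and hence $\mu\le\nu$. **Theorem 1 is proved.** ∎

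## 8. Consequences

### Wang's hypotheses

Hypothesis (H1) of [W] says that $\sup_xu(x,t)=1$ for all $t$. Hypothesis (H2) says that $u\to0$ uniformly as the space-time distance to $\{u\ge1-b_0\}$ tends to infinity. There $b_0$ is so small that a value $u\ge1-b_0$ triggers uniform invasion by the state $1$. Clearly (BW) implies both hypotheses.

Conversely, assume (H2). Then for all $\varepsilon,\varepsilon'>0$ there is $T$ such that $u(x,t)\ge\varepsilon'$ implies $u(x,t')\ge1-\varepsilon/2$ for $t'\ge t+T$. If (BW) failed for $\varepsilon$, a limit of translates would satisfy $u_\infty(0,0)\ge\varepsilon$ and $u_\infty(\cdot,0)\le1-\varepsilon$. The implication above forces $u_\infty\to0$ uniformly as $t\to-\infty$. Small constants are supersolutions, so $u_\infty\equiv0$, a contradiction.

Thus Theorem 1 classifies exactly the solutions satisfying (H1)–(H2).

### Proof of Corollary 2

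(a) By (6.2) and injectivity, $u_\mu$ is such a wave if and only if $e^{a\tau(c-\kappa e\cdot\mathbf e_n)}\mu=\mu$ for all $\tau$.

(c) By (6.2) and monotonicity, $u_\mu(x+y,t+\tau)\ge u_\mu(x,t)$ whenever $|y|\le c\tau$. This gives the gradient bound. Monotonicity in $t$ is strict by the strong maximum principle, so each level set is a $(1/c)$-Lipschitz graph. The function $\Phi_\mu$ is bounded on it by the front property. The blow-down follows from
$$\varphi_\mu(x)=\max_{e\in\operatorname{supp}\mu}x\cdot e+o(|x|). \tag{8.1}$$

(b) A transition front has interfaces $\Gamma_t$ separating two regions, in which $u$ tends uniformly to $1$ and to $0$ with the distance from $\Gamma_t$. The definition in [H] requires that, for each radius, both regions contain balls of that radius within a uniformly bounded distance of every point of $\Gamma_t$. Hence both $u$ and $1-u$ satisfy the condition in (BW). In particular $u=u_\mu$ for some $\mu$.

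By (6.2), continuity and monotonicity, $u_\mu$ has a positive lower bound on each set $\{\Phi_\mu\ge-L\}$. Apply (BW) for $1-u$, with small $\varepsilon$, at a time when $u(x,t)=\frac12$. We obtain $L'$ such that every $x$ admits $y$ with $|y-x|\le L'$ and $\varphi_\mu(y)\le\varphi_\mu(x)-1$. Iterating and using (8.1), we find a direction $\xi$ with $\max_{e\in\operatorname{supp}\mu}\xi\cdot e<0$.

Conversely, suppose $|\xi|=1$ and $\xi\cdot e\ge\delta>0$ on $\operatorname{supp}\mu$. Then $\xi\cdot\nabla\varphi_\mu\ge\delta$. The sets $\Gamma_t=\{\Phi_\mu(\cdot,t)=0\}$ are uniformly Lipschitz graphs, and $|\Phi_\mu(x,t)|\asymp\operatorname{dist}(x,\Gamma_t)$. So $u_\mu$ is a transition front. ∎

### Proof of Theorem 3(b) and (c)

Thickness and (2.2) give
$$|\varphi_U+d|\le\frac{n-1}{c}\log(1+d)+O(1),\qquad d=\operatorname{dist}(\cdot,U). \tag{8.2}$$
If $\Phi_U(x_j,t_j)$ is unbounded, the limit is $0$ or $1$ by part (a). Otherwise $d_j=d(x_j)\to\infty$, and the measures
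$$e^{act_j}K(x_j-y)\mathbf 1_U(y)\,dy$$
have masses bounded above and away from zero. By (2.2) and (8.2), their mass outside $\{|y-x_j|\le d_j+\sqrt{d_j}\}$ tends to $0$.

Push these measures forward by $y\mapsto(y-x_j)/|y-x_j|$. A subsequence converges to some $\nu\in\mathcal M$, supported on the directions described in (b). The asymptotics of $\nabla\log K$ give
$$\Phi_U(x_j+x,t_j+t)\to\Phi_\nu(x,t).$$
By part (a), the limiting solution is a $\Phi_\nu$-front. It therefore has bounded width and equals some $u_\mu$. By (2.4), $\operatorname{supp}\mu=\operatorname{supp}\nu$. This proves (b).

Now assume (1.3), and let $\xi_j\in\overline U$ be nearest to $x_j$. For $y_j\in U$,
$$|y_j-x_j|^2\ge d_j^2+|y_j-\xi_j|^2-o(1)\,d_j|y_j-\xi_j| .$$
So $|y_j-x_j|/d_j\to1$ forces $|y_j-\xi_j|=o(d_j)$. Pass to a subsequence along which $(\xi_j-x_j)/d_j\to e$. By (b), $\mu$ is a multiple of the Dirac mass at $e$. Hence $u_\mu=g(x\cdot e+ct+h)$ for some $h$. ∎
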